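\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,algorithm,enumitem}
\usepackage[hidelinks]{hyperref}
\setenumerate{noitemsep,topsep=2pt,parsep=2pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}

\newcommand{\Test}{\textsc{Test}}
\newcommand{\sm}{\setminus}

\title{A Step Back Is Almost Free:\\
Beating $k/2$ for Matroid $k$-Parity and $k$-Matroid Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The matroid $k$-parity problem asks for a largest collection of prescribed $k$-element blocks whose union is independent in a matroid. It contains $k$-set packing and $k$-matroid intersection. Lee, Sviridenko, and Vondr\'ak (2010) showed that local search gives a $(k/2+\epsilon)$-approximation. Better ratios have since been found for set packing, and for matroid intersection when $k$ is sufficiently large. For three arbitrary matroids, $3/2+\epsilon$ has remained the best ratio known.

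Our main result is a randomized polynomial-time algorithm with ratio strictly below $k/2$, for every fixed $k\ge3$ and every matroid given by an independence oracle. In particular, the intersection of three matroids can be approximated within a constant smaller than $3/2$. The improvement is very small: the ratio we prove is $k/2-k^{-55}$.

The algorithm collects a linear number of compatible constant-size exchanges, each of which loses at most one block, and applies them all at once. It obtains a few perturbed solutions in this way and restarts local search from each. A rank inequality shows that these restarts cannot all end at ratio $k/2$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In the \emph{matroid $k$-parity} problem, the ground set of a matroid is partitioned into \emph{blocks} of size $k$. We seek as many blocks as possible whose union is independent, and we access the matroid only by asking whether a set is independent. The case $k=2$ generalizes graph matching and the intersection of two matroids. For $k\ge3$ the problem contains $3$-dimensional matching, so it is APX-hard~\cite{Kann}.

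The standard algorithm is local search, which exchanges a bounded number of blocks for as long as this enlarges the solution. Its ratio tends to $k/2$ as the bound grows. Hurkens and Schrijver~\cite{HS} proved this for set packing, where they also showed it to be tight. Lee, Sviridenko, and Vondr\'ak~\cite{LSV} proved it for all matroids. For set packing, one can pass $k/2$ by using color coding to find exchanges of logarithmic size~\cite{SW,Cygan,FY}. That search relies on feasibility being a matter of disjointness, which is not the case in a general matroid. This leaves a basic question. Can a polynomial-time algorithm beat $k/2$ in arbitrary matroids for every $k\ge3$? In particular, can it beat $3/2$ for the intersection of three matroids?

\subsection{Our results and techniques}

We answer both questions in the affirmative. For every fixed $k\ge3$, we give a randomized polynomial-time algorithm for matroid $k$-parity with approximation ratio $k/2-k^{-55}$ (Theorem~\ref{thm:main}). The result is qualitative. We have not optimized the constant or the degree of the polynomial, and we do not reach the ratio $(k+1)/3+\epsilon$ known for set packing.

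Our starting point is an idea from the work of Blum, Dickerson, Haghtalab, Procaccia, Sandholm, and Sharma on stochastic matching~\cite[Lemma~6.2 and Algorithm~3]{BDHPSS}. If a packing is far from optimal, it admits a \emph{linear number of disjoint} constant-size augmenting structures. These can be collected greedily, because committing to one structure spoils only a constant number of sets of the unknown optimum. They can then be used in parallel.

We use this idea at a local optimum, where no small augmenting structure is left. The structures we collect resemble long alternating paths. Each brings in $t$ blocks and removes at most $t+1$, for a large constant $t$. Together they change a constant fraction of the solution at almost no cost in size.

To see why this helps, think of $3$-set packing, with an optimum $B$ that is $3/2$ times as large as our solution $A$. The analysis of local search is then tight, and tightness is restrictive. A solution of size about $|A|$ that local search cannot lift above $|A|$ must cover exactly two points of almost every set of $B$, and almost no other points. Let $X_1$ be the solution obtained by applying our paths. It covers some new points, and it leaves \emph{holes}, that is, points that only $A$ covered. Fill the holes with further sets, removing sets of $A$ as needed, and call the result $X_2$. Repeat this to get $X_3$. A new point of $X_1$ stays covered in $X_2$ and $X_3$. So the set of $B$ through that point must contain a hole of each of $X_1,X_2,X_3$. These three holes are distinct, yet $A$ covers only two points of the set. Hence local search succeeds from one of the three solutions.

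Three things are needed to carry out this plan in a matroid. First, there are no points to count, so we replace the counting by rank inequalities (Section~\ref{sec:stuck}). Second, a set of very small rank can affect every block of $B$, and it can make a block appear to fill a hole when it does not. We remove this effect by contracting a small random set (Section~\ref{sec:pin}). Third, disjoint exchanges need not be jointly feasible, and the holes of an arbitrary path need not be fillable. We therefore collect each path together with the blocks that will fill two generations of its holes (Section~\ref{sec:scaffold}).

\subsection{Application to matroid intersection}

Given $k$ matroids on a common set of items, take their direct sum and let the $k$ copies of each item form a block. The solutions of this parity instance are the common independent sets. The same construction, with blocks padded by free elements, applies to \emph{$k$-matchoids}, in which there may be many matroids but each item belongs to at most $k$ of them (see~\cite{LSV}). Theorem~\ref{thm:main} therefore gives ratio $k/2-k^{-55}$ for both problems, and ratio $3/2-3^{-55}$ for the largest common independent set of three matroids.

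\section{Related work}

The relevant work falls into two groups, according to whether the constraint is disjointness or independence in a general matroid.

\subsection{Set packing}

Halld\'orsson~\cite{Hall} and Cygan, Grandoni, and Mastrolilli~\cite{CGM} used exchanges of logarithmic size to go below $k/2$ in quasi-polynomial time. Sviridenko and Ward~\cite{SW} made such searches polynomial. Cygan~\cite{Cygan} and F\"urer and Yu~\cite{FY} obtained $(k+1)/3+\epsilon$ in polynomial time. Recently, Hajiaghayi and Mittal~\cite{HM} obtained $k/4+O(\sqrt k)$ and showed that the leading constant is optimal unless $\mathsf{NP}\subseteq\mathsf{BPP}$.

Blum et al.~\cite{BDHPSS} study sets that exist only with some probability. They recover the guarantee of Hurkens and Schrijver with a constant number of queries per element. They do not consider matroids.

\subsection{Matroid constraints}

For $k=2$, parity is solvable in polynomial time for linearly represented matroids~\cite{Lovasz}. In the oracle model, an exact solution needs exponentially many queries~\cite{JK}, but local search gives an approximation scheme~\cite{LSV}. For larger $k$, Singer and Thiery~\cite{ST1,ST2} study weighted and submodular objectives and reach $k/2+o(k)$.

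The result closest to ours is again due to Hajiaghayi and Mittal~\cite{HM}. They obtain $(1/4+\epsilon)k$ for $k$-matchoids when $k$ is sufficiently large in terms of $\epsilon$. In that range their bound is much stronger than ours. Their theorem covers neither small $k$ nor general matroid $k$-parity. To our knowledge, the best published ratio in these cases is the $k/2+\epsilon$ of~\cite{LSV}.

Besides the idea of Blum et al., we borrow the induction by which Lee et al.~\cite{LSV} analyze local search. Lemma~\ref{lem:lsv} is their argument, restated in the form we need. Contracting a random sample to simplify a matroid is a familiar device; see Karger~\cite{Karger} and the repair step in~\cite{HM}. So is the general plan of passing a tight bound by studying the nearly tight instances; see, for example,~\cite{AB}.

\section{The Model}
\label{sec:model}

Fix $k\ge3$. An instance consists of a matroid $M$ with rank function $r$, and a partition $E$ of its ground set into blocks of size $k$. For $X\subseteq E$, we write $|X|$ for the number of blocks. In statements about rank, span, or independence, $X$ stands for the union of its blocks. We call $X$ a \emph{solution} if $r(X)=k|X|$. Ranks, bases, and circuits can be computed with polynomially many independence queries.

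We write $r(S\mid T)=r(S\cup T)-r(T)$. This quantity is submodular in $S$ and nonincreasing in $T$. The contraction $M/T$ has rank function $r(\cdot\mid T)$. We keep its ground set unchanged, so the elements of $T$ become loops. Every solution of $M/T$ is a solution of $M$. The inequality $r(I\mid T)\ge r(I)-r(T)$ gives the following.

\begin{fact}
\label{fact:repair}
An independent set can be made independent in $M/T$ by deleting at most $r(T)$ elements. Hence a solution can be made a solution of $M/T$ by discarding at most $r(T)$ blocks.
\end{fact}

An \emph{$s$-improvement} of a solution $X$ is a solution $Y$ with $|Y|=|X|+1$ and $|Y\sm X|\le s$. If there is none, $X$ is \emph{$s$-optimal}. A collection $Z$ of blocks is \emph{loose over $X$} if we can choose $k-1$ elements from each of its blocks so that the set of all chosen elements is independent in $M/X$. This holds, in particular, if $Z=\{b_1,b_2,\dots\}$ and $r(b_i\mid X\cup\{b_1,\dots,b_{i-1}\})\ge k-1$ for all $i$.

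A standard example shows why it does not suffice to increase $s$.

\begin{example}
Take a cubic graph on $n$ vertices with girth larger than $s$. Create a point for every half-edge and an extra point for every edge. Each vertex gives a triple, consisting of its three half-edges. Each edge gives a triple, consisting of its two halves and its extra point. Packing these triples is a $3$-parity problem in a partition matroid. The vertex triples form a solution of size $n$, and the edge triples form one of size $3n/2$. Any nonempty set of at most $s$ edges is a forest, so it touches more vertices than it has edges. Hence the vertex triples are $s$-optimal.
\end{example}

In this example one can exchange a long path at the cost of a single triple. In a general instance, however, the paths that we find may consist of blocks unrelated to any optimum. Our analysis must work for those paths too.

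\section{Algorithm: $(k/2-k^{-55})$-approximation}
\label{sec:main}

We use the following constants, all of which depend only on $k$:
\[
\eta=k^{-19},\quad \lambda=k^{-22},\quad \delta=k^{-54},\quad
s=(2k+1)^{\lceil\log_2(k/\delta)\rceil+1},\quad t=ks/\delta,\quad m=2k^2 .
\]
Algorithm~\ref{alg:main} holds a solution $A$ of size $n$ and makes repeated attempts to find a larger one. An attempt has two stages, given later as Algorithms~\ref{alg:pin} and~\ref{alg:scaffold}. Both stages construct solutions $X$ and call $\Test(X)$. This routine applies $s$-improvements to $X$, by a fixed deterministic rule, until none is left. If the result has more than $n$ blocks, the attempt ends at once and \emph{succeeds}.

\begin{algorithm}[ht]
\caption{\textsc{Local Search with Perturbations}}
\label{alg:main}
{\bf Input}: A matroid $M$ and a partition $E$ into blocks of size $k$.
\begin{enumerate}
\item Set $A\gets\emptyset$.
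\item \label{step:loop} Let $n=|A|$.
\begin{enumerate}
\item If $n<4t$, search exhaustively for a solution of size $n+1$.
\item Otherwise, make up to $\lceil\log_2(100(|E|+1))\rceil$ independent attempts. Each runs Algorithm~\ref{alg:pin} on $A$ to obtain a collection $W$, and then runs Algorithm~\ref{alg:scaffold} on $(A,W)$.
\end{enumerate}
\item If a larger solution was found, assign it to $A$ and return to Step~\ref{step:loop}. Otherwise output $A$.
\end{enumerate}
\end{algorithm}

\begin{theorem}
\label{thm:main}
For every fixed $k\ge3$, Algorithm~\ref{alg:main} uses polynomial time and polynomially many independence queries. With probability at least $0.99$, it returns a solution $A$ with $\mathrm{OPT}\le(k/2-k^{-55})\,|A|$.
\end{theorem}

For the analysis, fix a maximum solution $B$, and put $\Delta=\delta n$ and $\Lambda=4k\Delta$. We study one attempt under the assumption
\begin{equation}
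\label{eq:assume}
n\ge4t\qquad\text{and}\qquad kn-2|B|\le\Delta .
\end{equation}
Note that $\Delta\ge1$. Call a collection $W\subseteq E$ \emph{good} if $r(W\mid A)\le\lambda n$, and all but at most $\lambda n$ blocks $b\in B$ satisfy $r(b\mid A\cup W)\le k-2$. The two stages have the following guarantees, proved in Sections~\ref{sec:pin} and~\ref{sec:scaffold}.

\begin{lemma}
\label{lem:pin}
Under~\eqref{eq:assume}, with probability at least $1/2$, Algorithm~\ref{alg:pin} succeeds or returns a good $W$.
\end{lemma}

\begin{lemma}
\label{lem:scaffold}
Under~\eqref{eq:assume}, if $W$ is good, then Algorithm~\ref{alg:scaffold} succeeds.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Step~\ref{step:loop} is executed at most $|E|+1$ times. Every loop in Algorithms~\ref{alg:pin} and~\ref{alg:scaffold} and in \Test{} has $O(|E|)$ iterations. Each iteration enumerates tuples of a bounded number of blocks and computes ranks. So the running time is polynomial.

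If the algorithm stops with $n<4t$, then $A$ is optimal. Whenever~\eqref{eq:assume} holds, each attempt succeeds with probability at least $1/2$, by the two lemmas. A union bound shows that the algorithm stops under~\eqref{eq:assume} with probability at most $0.01$. In the remaining case it stops with $kn-2|B|>\delta n$, and then $|B|<(k/2-\delta/2)n\le(k/2-k^{-55})n$.
\end{proof}

\section{The Structure of Stuck Solutions}
\label{sec:stuck}

We assume~\eqref{eq:assume} from here through Section~\ref{sec:scaffold}. Call a solution $X$ \emph{stuck} if $|X|\ge n-n/t$ and $\Test(X)$ ends with at most $n$ blocks. Every solution that we test has size at least $n-n/t$. So all tested solutions are stuck, unless the attempt succeeds. In this section we derive two inequalities that any family of stuck solutions must satisfy.

We begin with the bound of Lee et al.~\cite{LSV}, in a form that also counts loose blocks. It holds in every instance, and its proof is in Appendix~\ref{app:lsv}.

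\begin{lemma}
\label{lem:lsv}
Let $j\ge0$, let $X$ be a $(2k+1)^{j+1}$-optimal solution, and let $B$ be any solution. Then $|B|\le k|X|$, and every $Z\subseteq B$ that is loose over $X$ satisfies $|Z|\le k|X|-2|B|+2^{-j}|B|$.
\end{lemma}

The next lemma is the matroid version of the statement that a stuck solution covers two points of almost every optimal set, and almost nothing else.

\begin{lemma}
\label{lem:balanced}
Let $X$ be stuck. Then every $Z\subseteq B$ that is loose over $X$ has $|Z|\le3\Delta$. Moreover,
\begin{equation}
\label{eq:balanced}
\bigl|\,r(X\mid B\sm H)-2|H|\,\bigr|\le\Lambda\qquad\text{for every }H\subseteq B .
\end{equation}
\end{lemma}

\begin{proof}
Let $X^*$ be the $s$-optimal solution at which $\Test(X)$ ends. Apply Lemma~\ref{lem:lsv} to $X^*$ with $j=\lceil\log_2(k/\delta)\rceil$. We get $|B|\le kn$, so $2^{-j}|B|\le\Delta$. Hence subcollections of $B$ that are loose over $X^*$ have size at most $2\Delta$. Taking the empty collection gives $2|B|\le kn+\Delta$.

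The test makes at most $n/t$ improvements, so $r(X^*\mid X)\le ksn/t=\Delta$. By Fact~\ref{fact:repair}, a collection that is loose over $X$ becomes loose over $X^*$ after at most $\Delta$ blocks are discarded. This proves the first claim.

Now build $Z\subseteq B$ by adding a block $b$ as long as some $b$ has $r(b\mid X\cup Z)\ge k-1$. The result is loose, so $|Z|\le3\Delta$, and every $b\in B$ has $r(b\mid X\cup Z)\le k-2$. Since $r(X)\le kn\le2|B|+\Delta$,
\[
r(X\mid B\sm H)\le r(X\cup Z)+(k-2)|B\sm H|-k|B\sm H|\le 2|H|+(3k+1)\Delta .
\]
For the lower bound, submodularity and the independence of $B$ give
\[
r(X\mid B\sm H)+r(X\mid H)\ge r(X)\ge kn-\Delta\ge2|B|-2\Delta .
\]
Applying the upper bound to $r(X\mid H)$ yields $r(X\mid B\sm H)\ge2|H|-(3k+3)\Delta$. Finally, $3k+3\le4k$.
\end{proof}

In particular, $r(X)\ge2|B|-\Lambda$ and $r(X\mid B)\le\Lambda$ for every stuck $X$.

To use~\eqref{eq:balanced}, we distribute the rank of a set $Y$ among the blocks of $B$. Fix an order on $B$, let $B_{<b}$ consist of the blocks before $b$, and define the integer
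\[
\mu_Y(b)=k-r(b\mid Y\cup B_{<b}) .
\]
It is nondecreasing in $Y$. If $B'\subseteq B$ and $b\in B\sm B'$, then adding $b$ to $B'$ lowers $r(Y\mid B')$ by exactly $k-r(b\mid Y\cup B')$. This is at least $\mu_Y(b)$ when $B'\supseteq B_{<b}$. Adding the blocks of $H$ to $B\sm H$ in order, we obtain
\begin{equation}
\label{eq:chain}
r(Y\mid B\sm H)-r(Y\mid B)\ge\sum_{b\in H}\mu_Y(b),\qquad\text{with equality for }H=B .
\end{equation}

The first inequality formalizes the argument with three holes from Section~\ref{sec:intro}.

\begin{lemma}
\label{lem:four}
Let $X_0,X_1,X_2,X_3$ be stuck. Put $Y=X_0\cup X_1$ and $I_j=X_j\cap\dots\cap X_3$, and let $e_j=r(Y\mid X_j\cup I_{j+1})$ for $j=0,1,2$. Then
\[
r(X_1\mid X_0)\le e_0+e_1+e_2+7\Lambda .
\]
\end{lemma}

\begin{proof}
Let $H=\{b\in B:\mu_Y(b)\ge3\}$ and $\kappa=\sum_{b\in H}(\mu_Y(b)-2)$. Then $|H|\le\kappa$. By the equality in~\eqref{eq:chain},
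\[
\kappa\ge r(Y)-r(Y\mid B)-2|B|\ge r(Y)-2\Lambda-(r(X_0)+\Lambda)=r(X_1\mid X_0)-3\Lambda .
\]
Let $\rho$ be the rank function of $M/(B\sm H)$. Inequality~\eqref{eq:chain} gives $\rho(Y)\ge2|H|+\kappa$, and~\eqref{eq:balanced} gives $\rho(X_j)\le2|H|+\Lambda$. Since $I_j\subseteq X_j$, for $j=0,1,2$ we have
\[
\rho(I_{j+1}\mid I_j)\ge\rho(I_{j+1}\mid X_j)\ge\rho(Y)-e_j-\rho(X_j)\ge\kappa-e_j-\Lambda .
\]
The sets $I_0\subseteq I_1\subseteq I_2\subseteq I_3=X_3$ are nested. So the three left-hand sides sum to at most $\rho(X_3)\le2\kappa+\Lambda$. It follows that $\kappa\le e_0+e_1+e_2+4\Lambda$.
\end{proof}

The second inequality says that stuck solutions which differ only in a small common part cannot span much together.

\begin{lemma}
\label{lem:many}
Let $X,X_1,\dots,X_m$ be stuck, and let $D\subseteq X$ be such that $X\sm D\subseteq X_i$ for all $i$. Then
\[
r(X_1\cup\dots\cup X_m\mid X)\le k^2|D|+3m\Lambda .
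\]
\end{lemma}

\begin{proof}
Let $Y=X\sm D$ and $H=\{b\in B:\mu_Y(b)<\mu_X(b)\}$. The equality in~\eqref{eq:chain} gives $|H|\le r(X)-r(Y)=k|D|$. Applying~\eqref{eq:chain} first to $Y$ and then to $X$,
\[
r(Y\mid H)\ge\sum_{b\in B\sm H}\mu_Y(b)=\sum_{b\in B\sm H}\mu_X(b)\ge r(X)-r(X\mid B\sm H)\ge2|B\sm H|-2\Lambda .
\]
On the other hand, $r(X_i\mid H)\le2|B\sm H|+\Lambda$ and $Y\subseteq X_i$. Hence $r(X_i\mid Y\cup H)\le3\Lambda$ for each $i$. The rank in the statement is therefore at most $r(H)+3m\Lambda$.
\end{proof}

\section{First Stage: Contracting a Small Set}
\label{sec:pin}

The proof of Lemma~\ref{lem:balanced} shows that there is a small $Z\subseteq B$ with $r(b\mid A\cup Z)\le k-2$ for all $b\in B$. We do not know $B$, so we must find a substitute for $Z$. We would like to contract a random sample of the blocks of $B$ that violate this inequality. Each of them can be swapped for a single block of $A$. So we pick a random $a\in A$ and contract \emph{all} the blocks that can replace it. Two greedy steps first ensure that these lists have bounded rank.

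Algorithm~\ref{alg:pin} uses the following notation. Once Step~\ref{step:hub} is over, the solutions $X_0,\dots,X_3$ are fixed and have size $n$. If the attempt is still running, then they and $A$ are maximal. So for a block $e$ with $r(e\mid A\cup C)=k-1$, we have $r(e\mid X_j)=k-1$. Thus $X_j\cup\{e\}$ contains a unique circuit, which we denote by $\Gamma_j(e)$. We call $e$ \emph{$j$-thin} if this circuit meets at most three blocks of $A\sm D$. For the current $W\supseteq C$ and for $a\in A\sm D$, define
\[
L(j,a)=\{e\in E:\ r(e\mid A\cup W)=k-1,\ e\text{ is $j$-thin, and }\Gamma_j(e)\text{ meets }a\}.
\]

\begin{algorithm}[ht]
\caption{\textsc{Finding a Set to Contract}}
\label{alg:pin}
{\bf Input}: A solution $A$ of size $n$.
\begin{enumerate}
\item Call $\Test(A)$. Set $C,D\gets\emptyset$ and $X_0,X_1,X_2,X_3\gets A$.
\item \label{step:hub} While there are a block $e$ with $r(e\mid A\cup C)=k-1$ and distinct $a_0,\dots,a_3\in A\sm D$ such that every $X_j-a_j+e$ is a solution: make these four swaps, add $e$ to $C$, and add $a_0,\dots,a_3$ to $D$.\\ Afterwards, test $X_0,\dots,X_3$.
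\item Set $W\gets C$, $Q\gets D$, and $X_{j,i}\gets X_j$ for $0\le j\le3$ and $1\le i\le m$.
\item \label{step:rich} While some $j$ and $a\in A\sm Q$ have $r(L(j,a)\mid A\cup W)\ge m$, do
\begin{enumerate}
\item Choose $e_1,\dots,e_m\in L(j,a)$, not necessarily distinct, with $r(\{e_1,\dots,e_m\}\mid A\cup W)\ge m$.
\item For each $i$, replace $a$ by $e_i$ in $X_{j,i}$, add $e_i$ to $W$, and add to $Q$ every block of $A$ that meets $\Gamma_j(e_i)$.
\end{enumerate}
Afterwards, test every $X_{j,i}$.
\item \label{step:sample} Repeat $T=\lceil192k\Delta/\lambda\rceil$ times: draw $(j,a)$ uniformly from $\{0,\dots,3\}\times A$, and if $a\notin Q$, add all of $L(j,a)$ to $W$.
\item Output $W$.
\end{enumerate}
\end{algorithm}

\begin{lemma}
\label{lem:greedy}
Every $X_{j,i}$ is a solution of size $n$. If no test succeeds, then at the end of Step~\ref{step:rich}:
\begin{enumerate}[label=(\roman*)]
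\item every block $e$ with $r(e\mid A\cup C)=k-1$ is $j$-thin for some $j$;
\item $|Q\cup C|\le\lambda n/(8k)$ and $r(W\mid A)\le\lambda n/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $X_{j,i}$ arises from $X_j$ by replacing $a^1,\dots,a^p$ with $e^1,\dots,e^p$, in this order. Each $e^\ell$ had rank $k-1$ over $A\cup W$ when it was chosen. So the set $S$ of all elements of $X_j\cup\{e^1,\dots,e^p\}$ has rank at least $kn+(k-1)p$. Pick $y^\ell\in a^\ell\cap\Gamma_j(e^\ell)$. By the update of $Q$, the circuit $\Gamma_j(e^\ell)$ contains none of $y^{\ell+1},\dots,y^p$. By induction on $\ell$, the set $S\sm\{y^1,\dots,y^p\}$ therefore spans every $y^\ell$. It has $kn+(k-1)p$ elements, so it is independent. It contains $X_{j,i}$, which is thus a solution.

For (i), note that $X_j-a+e$ is a solution exactly when $\Gamma_j(e)$ meets $a$. If $e$ were not $j$-thin for any $j$, each $a_j$ would have at least four possible values. We could choose them distinct, and Step~\ref{step:hub} would not have ended.

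For (ii), the four solutions of Step~\ref{step:hub} are obtained from $A\cup C$ by deleting four disjoint collections. So in Lemma~\ref{lem:four} we have $Y=A\cup C$ and $e_0=e_1=e_2=0$. This gives $r(C\mid A)=(k-1)|C|\le7\Lambda$, and hence $|C|\le4\Lambda$.

Let $p_j$ be the number of iterations of Step~\ref{step:rich} with index $j$. By submodularity, $r(\bigcup_iX_{j,i}\mid X_j)\ge mp_j$. Lemma~\ref{lem:many} gives $mp_j\le k^2p_j+3m\Lambda$, so $p_j\le6\Lambda$. There are thus at most $24\Lambda$ iterations. Each adds at most $3m$ blocks to $Q$ and at most $m$ blocks to $W$. Therefore
\[
|Q\cup C|\le20\Lambda+72m\Lambda\le600k^3\Delta,\qquad r(W\mid A)\le7\Lambda+24km\Lambda\le200k^4\Delta .
\]
Both bounds in (ii) follow, because $\Delta=k^{-32}\lambda n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pin}]
The algorithm is deterministic before Step~\ref{step:sample}, and we may assume that no test succeeds. As $W$ grows, the lists shrink. So each draw raises $r(W\mid A)$ by less than $m$. The total increase is at most $mT\le400k^3\Delta/\lambda=400k^{-7}\lambda n\le\lambda n/2$. Hence the final $W$ has $r(W\mid A)\le\lambda n$.

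Let $S=\{b\in B:r(b\mid A\cup W)=k-1\}$. No block has rank $k$ over $A$, because $A$ is maximal. So $S$ only shrinks, and $W$ is good if $|S|\le\lambda n$ at the end. Call a draw \emph{productive} if the list it adds contains a block of $B$. Choosing one such block from each productive draw gives a collection that is loose over $A$. By Lemma~\ref{lem:balanced}, there are at most $3\Delta$ productive draws.

Suppose that $|S|>\lambda n$ just before a draw. By Lemma~\ref{lem:greedy}(i), there is a $j$ for which the collection $S_j$ of $j$-thin blocks in $S$ has size at least $\lambda n/4$. Let $R\subseteq X_j$ consist of the blocks that meet $\Gamma_j(b)$ for some $b\in S_j$. Every $b\in S_j$ has $r(b\mid R)\le k-1$, so
\[
k|S_j|-k|R|\le r(S_j\mid R)\le(k-1)|S_j| .
\]
Thus $|R|\ge\lambda n/(4k)$. By Lemma~\ref{lem:greedy}(ii), at least $\lambda n/(8k)$ blocks $a\in R$ lie in $A\sm Q$. For each of them the draw $(j,a)$ is productive. So the draw is productive with conditional probability at least $\lambda/(32k)$.

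If $|S|>\lambda n$ at the end, then this held before all $T$ draws. Taking expectations,
\[
\Pr[\,|S|>\lambda n\text{ at the end}\,]\cdot T\cdot\frac{\lambda}{32k}\le3\Delta ,
\]
and so this probability is at most $1/2$.
\end{proof}

\section{Second Stage: Collecting Many Small Exchanges}
\label{sec:scaffold}

Let $W_0$ be a basis of $W$ in $M/A$, and let $M'=M/W_0$, with rank function $r'$. Then $A$ is a solution of $M'$, and $r'(e\mid A)=r(e\mid A\cup W)$ for every block $e$. In the analysis we assume that $W$ is good, so $|W_0|\le\lambda n$. For $D\subseteq A$ and $N\subseteq E$, define
\[
h(D,N)=r'\bigl(A\mid(A\sm D)\cup N\bigr).
\]
This counts the holes that remain when $D$ is removed and $N$ is added.

Call $N\subseteq E$ \emph{regular} if it is a solution of $M'$, each $e\in N$ has $r'(e\mid A)=k-2$, and $r'(N\mid A)=(k-2)|N|$. A regular collection is disjoint from $A$, and its subcollections are regular.

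A \emph{scaffold of order $q$} consists of collections $C\subseteq N_1\subseteq N_2$ and $D_1\subseteq D_2\subseteq A$ such that:
\begin{enumerate}[label=(S\arabic*),leftmargin=3.5em]
\item $N_2$ is regular;
\item $(A\sm D_1)\cup C$ and $(A\sm D_2)\cup N_1$ are solutions of $M'$;
\item $|C|=qt$, $|D_1|\le q(t+1)$, and $|N_2|\le8k^2qt$;
\item $h(D_1,N_1)\le qt/4$ and $h(D_2,N_2)\le qt/4$.
\end{enumerate}
Informally, $C$ and $D_1$ form $q$ long paths. The blocks of $N_1$ can fill most of their holes, at the price of removing blocks of $D_2$. The blocks of $N_2$ can fill most of the holes that this creates. All four conditions can be checked with the oracle. An \emph{extension} of a scaffold of order $q$ is a scaffold of order $q+1$ obtained by adding at most $8k^2t$ blocks to each of the five collections.

\begin{algorithm}[ht]
\caption{\textsc{Building and Using a Scaffold}}
\label{alg:scaffold}
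{\bf Input}: A solution $A$ of size $n$ and a collection $W$.
\begin{enumerate}
\item Start from the empty scaffold, of order $q=0$.
\item While $qt<\eta n$, search exhaustively for an extension and adopt it. If there is none, abandon the attempt.
\item Set $X_0\gets A$ and $X_1\gets(A\sm D_1)\cup C$.
\item Obtain $X_2$ from $X_1$ by Lemma~\ref{lem:push}, with $N=N_1$ and $K=A\sm D_2$.
\item Obtain $X_3$ from $X_2$ by Lemma~\ref{lem:push}, with $N=N_2$ and $K=\emptyset$.
\item Test $X_0,\dots,X_3$.
\end{enumerate}
\end{algorithm}

\subsection{Regular blocks behave like pairs}

Let $\mathcal R$ be regular, and let $F$ be a basis of $\mathcal R$ in $M'/A$. It has exactly $k-2$ elements in each block of $\mathcal R$. We call the other two elements the \emph{pair} of the block. Let $M''=M'/F$, with rank function $r''$. In $M''$, the set $A$ is independent, the union of all the pairs is independent, and $A$ spans every pair.

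For $N\subseteq\mathcal R$, the elements of $F$ outside $N$ are independent in $M'/(A\cup N)$. Hence, for all $A'\subseteq A$,
\[
r'(A'\cup N)=r''(A'\cup N)+(k-2)|N| .
\]
This has two consequences. First, $A'\cup N$ is a solution of $M'$ if and only if $A'$ together with the pairs of $N$ is independent in $M''$. Second,
\begin{equation}
\label{eq:holes}
h(D,N)=kn-r''\bigl((A\sm D)\cup N\bigr).
\end{equation}
When we work in $M''$, a block of $\mathcal R$ stands for its pair. For a collection $P$, we write $d(P)=kn-2|P|$.

We need three lemmas about pairs. The first shows that holes can be filled with no loss in size.

\begin{lemma}
\label{lem:push}
Let $N$ be regular, $N'\subseteq N$, and $K\subseteq A'\subseteq A$. Suppose that $X=A'\cup N'$ and $K\cup N$ are solutions of $M'$. Then we can find in polynomial time a solution $X^+=A^+\cup N^+$ of $M'$ with
\[
K\subseteq A^+\subseteq A',\qquad N'\subseteq N^+\subseteq N,\qquad |X^+|\ge|X|,\qquad h(A\sm A',N^+)=h(A\sm A',N).
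\]
\end{lemma}

\begin{proof}
Work in $M''$ for $\mathcal R=N$. Extend $A'\cup N'$ to a basis of $A'\cup N$. Let $N^+$ consist of the pairs that meet this basis, and let $p=|N^+\sm N'|$. Then $A'\cup N^+$ has the same rank as $A'\cup N$, which gives the last equality. Its number of elements exceeds its rank by at most $p$. So extending $K\cup N^+$ to a basis of $A'\cup N^+$ omits at most $p$ elements, all from $A'\sm K$. Remove the blocks that contain them from $A'$ to get $A^+$.
\end{proof}

The second lemma produces an exchange that plays the role of a long alternating path.

\begin{lemma}
\label{lem:path}
In any matroid, let $A_0$ be a collection of blocks and $P$ a collection of pairs, all disjoint. Suppose that $A_0$ is independent, $P$ is independent, and $|P|\ge|A_0|+t$. Then there are $C'\subseteq P$ and $D'\subseteq A_0$ such that $|C'|=t$, $|D'|\le t+1$, and $(A_0\sm D')\cup C'$ is independent.
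\end{lemma}

\begin{proof}
Choose $P^*\subseteq P$ and $D^*\subseteq A_0$ such that $(A_0\sm D^*)\cup P^*$ is independent, $|P^*|\ge|D^*|+t$, and $|D^*|$ is minimum. The choice $(P,A_0)$ shows that this is possible. Extend $(A_0\sm D^*)\cup P^*$ to a basis of $A_0\cup P^*$, and let $O$ be the set of omitted elements.

Every block of $D^*$ has at least two elements in $O$. A block with none could be dropped from $D^*$. If a block had exactly one, the fundamental circuit of that element would meet a pair of $P^*$, since $A_0$ is independent. We could then drop the block from $D^*$ and the pair from $P^*$. Either case contradicts minimality.

Contract the elements of $A_0$ outside $O$. Now $O$ and $P^*$ are each independent, and $P^*$ spans $O$, so $|O|\le2|P^*|$. Starting from empty collections, we maintain $C'\subseteq P^*$ and $D'\subseteq D^*$ with $|D'|\le|C'|+1$. We also keep independent the set $I$ formed by $C'$ and the elements of $O$ outside $D'$.

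Suppose $|C'|<t$. Enlarge $D'$ to size $\min\{|C'|+1,|D^*|\}$. If $D'=D^*$, then $D^*$ and any $t$ pairs of $P^*$ prove the lemma. Otherwise $I$ has at most $|O|-2|D'|+2|C'|<2|P^*|$ elements, so some element of $P^*$ can be added to it. Add the whole pair of this element to $C'$. This creates at most one circuit, and that circuit meets $O$ because $P^*$ is independent. Adding one block to $D'$ destroys it. We continue until $|C'|=t$.
\end{proof}

The third lemma says that, outside a small exceptional collection $K$, new holes can be almost entirely filled by a proportional number of pairs.

\begin{lemma}
\label{lem:cover}
Let $N\cup P$ be regular and $D\subseteq A$. There is $K\subseteq A\sm D$ with $|K|\le28k\,d(P)$ that has the following property. For every $D'\subseteq A\sm(D\cup K)$, there is $N'\subseteq P$ with $|N'|\le k|D'|$ and
\[
h(D\cup D',N\cup N')\le h(D,N)+\frac{|D'|}{28k}.
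\]
\end{lemma}

\begin{proof}
Put $\theta=1/(28k)$, and let $f(S)=h(D\cup S,N\cup P)$ for $S\subseteq A\sm D$. By~\eqref{eq:holes}, $f$ is supermodular and $0\le f\le d(P)$. Let $K$ maximize $f(S)-\theta|S|$. Then $\theta|K|\le f(K)-f(\emptyset)\le d(P)$. For $D'$ disjoint from $K$,
\[
f(D')-f(\emptyset)\le f(K\cup D')-f(K)\le\theta|D'| .
\]
Since $f(\emptyset)\le h(D,N)$, the desired inequality holds for $N'=P$.

Now start from $N'=\emptyset$, where the left-hand side is at most $h(D,N)+k|D'|$. While the inequality fails, $(A\sm(D\cup D'))\cup N\cup N'$ does not span $P$ in $M''$. So some pair of $P$ lowers the left-hand side by at least one, and we add it. This happens at most $k|D'|$ times.
\end{proof}

\subsection{The scaffold can always be extended}

We now follow the greedy argument of Blum et al.~\cite{BDHPSS}. Whatever the algorithm has chosen so far spoils only a proportional part of $B$, and the rest of $B$ supplies one more constant-size structure.

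\begin{lemma}
\label{lem:survive}
For every regular $N$, there is $P\subseteq B\sm N$ such that $N\cup P$ is regular and $d(P)\le15\lambda n+6k|N|$.
\end{lemma}

\begin{proof}
Discard the at most $\lambda n$ blocks $b\in B$ with $r'(b\mid A)>k-2$. By Fact~\ref{fact:repair}, discarding at most $\lambda n+k|N|$ more leaves a solution $B'$ of $M/(W_0\cup N)$. By~\eqref{eq:assume}, $d(B')\le5\lambda n+2k|N|$. Also,
\[
r'(B'\mid A\cup N)\ge k|B'|-kn=(k-2)|B'|-d(B').
\]
A basis of $B'$ in $M'/(A\cup N)$ has at most $k-2$ elements in each block. So it has exactly $k-2$ in all but at most $d(B')$ blocks. Let $P$ consist of the blocks in which it has exactly $k-2$. Then $N\cup P$ is regular and $d(P)\le3d(B')$.
\end{proof}

\begin{lemma}
\label{lem:extend}
Every scaffold of order $q$ with $qt<\eta n$ has an extension.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:survive} and (S3), there is $P_2\subseteq B\sm N_2$ such that $\mathcal R=N_2\cup P_2$ is regular and $d(P_2)\le49k^3\eta n$. We work in the corresponding matroid $M''$. We first set aside exceptional blocks, starting with the last layer. Then we build the extension, starting with the first layer.

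\emph{Exceptional blocks.} Let $K_2\subseteq A\sm D_2$ be given by Lemma~\ref{lem:cover} for $(N_2,P_2,D_2)$. The pairs of $P_2$ are independent in $M''/N_1$. Discarding at most $k|K_2|$ of them leaves a collection $P_1$ that is independent in $M''/(N_1\cup K_2)$. It satisfies $d(P_1)\le d(P_2)+2k|K_2|\le57k^2d(P_2)$.

Let $K_1\subseteq A\sm D_1$ be given by Lemma~\ref{lem:cover} for $(N_1,P_1,D_1)$. Discarding at most $k|K_1|$ pairs of $P_1$ leaves a collection $P_0$ that is independent in $M''/(C\cup K_1\cup K_2)$. In the same way,
\[
d(P_0)\le57k^2d(P_1)\le57^2\cdot49\cdot k^7\eta n=159201\,k^{-12}n\le n/2 .
\]
As $k\ge3$, this gives $|P_0|\ge5n/4\ge n+t$.

\emph{The path.} By (S2), the collection $A_0=A\sm(D_1\cup K_1\cup K_2)$ is independent in $M''/(C\cup K_1\cup K_2)$. Apply Lemma~\ref{lem:path} to $A_0$ and $P_0$ in this matroid. We get $C'\subseteq P_0$ and $D_1'\subseteq A_0$, with $|C'|=t$ and $|D_1'|\le t+1$, such that $(A\sm(D_1\cup D_1'))\cup C\cup C'$ is independent in $M''$.

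\emph{The first layer.} The collection $D_1'$ avoids $K_1$. So Lemma~\ref{lem:cover} supplies at most $k(t+1)$ pairs of $P_1$ for it. Let $N_1'$ consist of these pairs and $C'$. Then $|N_1'|\le3kt$ and
\[
h(D_1\cup D_1',N_1\cup N_1')\le h(D_1,N_1)+t/4 .
\]

\emph{The second layer.} By (S2), $(A\sm D_2)\cup N_1$ is independent. By the choice of $P_1$, so is $K_2\cup N_1\cup N_1'$. Extend the latter to a basis of $(A\sm D_2)\cup N_1\cup N_1'$. This omits at most $2|N_1'|$ elements, all from $A\sm(D_2\cup K_2)$. Let $D_2'$ consist of the blocks that contain them, together with $D_1'\sm D_2$. Then $|D_2'|\le7kt$, and $(A\sm(D_2\cup D_2'))\cup N_1\cup N_1'$ is independent.

The collection $D_2'$ avoids $K_2$. So Lemma~\ref{lem:cover} supplies at most $7k^2t$ pairs of $P_2$ for it. Let $N_2'$ consist of these pairs and $N_1'$. Then $|N_2'|\le8k^2t$ and
\[
h(D_2\cup D_2',N_2\cup N_2')\le h(D_2,N_2)+t/4 .
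\]

Add $C',N_1',N_2',D_1',D_2'$ to the corresponding collections. The required inclusions hold by construction. Condition (S1) holds because $N_2\cup N_2'\subseteq\mathcal R$, and we have verified (S2)--(S4).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scaffold}]
By Lemma~\ref{lem:extend}, Algorithm~\ref{alg:scaffold} reaches a scaffold of order $q=\lceil\eta n/t\rceil\le n/t$. Conditions (S1) and (S2) justify both uses of Lemma~\ref{lem:push}. The resulting solutions satisfy $|X_3|\ge|X_2|\ge|X_1|\ge n-q$. Suppose that no test succeeds. Then $X_0,\dots,X_3$ are stuck.

We apply Lemma~\ref{lem:four}, in which $Y=A\cup C$. The collections $X_j\sm A$ increase with $j$, so $I_j\supseteq X_j\sm A\supseteq C$ for $j\ge1$. In particular, $e_0=0$. Contracting $W_0$ lowers a conditional rank by at most $|W_0|$. So the last equality in Lemma~\ref{lem:push} gives
\begin{align*}
e_1&\le|W_0|+h(D_1,X_2\sm A)=|W_0|+h(D_1,N_1),\\
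e_2&\le|W_0|+h(A\sm X_2,X_3\sm A)=|W_0|+h(A\sm X_2,N_2)\le|W_0|+h(D_2,N_2),
\end{align*}
where the final step uses $A\sm X_2\subseteq D_2$. By (S4), $e_0+e_1+e_2\le2\lambda n+qt/2$.

On the other hand, $C$ is regular, so $r(X_1\mid X_0)\ge r'(C\mid A)=(k-2)qt\ge qt$. Lemma~\ref{lem:four} now yields
\[
\eta n\le qt\le4\lambda n+14\Lambda=(4k^{-3}+56k^{-34})\,\eta n<\eta n ,
\]
a contradiction.
\end{proof}

\section{Conclusions \& future research}

We have shown that $k/2$ is not the approximation threshold of matroid $k$-parity for any $k\ge3$, and that $3/2$ is not the threshold for the intersection of three matroids. Every search in the algorithm involves a bounded number of blocks. The gain comes from committing to linearly many slightly losing exchanges before asking for an improvement.

\subsection{Open theoretical problems}

The main problem is quantitative. Our analysis uses the rigidity of instances whose ratio is almost exactly $k/2$, and it says nothing about instances further from that value. Can arbitrary matroids match the ratio $(k+1)/3+\epsilon$ of set packing, and in particular $4/3+\epsilon$ for $k=3$?

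A second problem is derandomization. Randomness is used only in Step~\ref{step:sample} of Algorithm~\ref{alg:pin}, so it would suffice to compute a polynomial-size list that contains a good $W$.

Finally, our result concerns cardinality only. We do not know how to obtain a ratio below $3/2$ for the weighted intersection of three matroids.

\appendix

\section{Missing Proofs from Section~\ref{sec:stuck}}
\label{app:lsv}

The argument in this appendix follows Lee, Sviridenko, and Vondr\'ak~\cite{LSV}. It swaps in all the loose blocks at once, contracts them, and shows that a small improvement in the contraction lifts to a small improvement of the original solution.

\begin{lemma}
\label{lem:lift}
Let $\sigma\ge1$, let $X$ be a $(2k+1)\sigma$-optimal solution, and let $Z$ be a solution that is loose over $X$. Then $|Z|\le|X|$, and some $X'\subseteq X$ with $|X'|=|X|-|Z|$ is a $\sigma$-optimal solution of $M/Z$.
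\end{lemma}

\begin{proof}
Assume first that $|Z|\le|X|$. Let $F$ be the set of chosen elements that witnesses looseness, and let $G$ consist of the other $|Z|$ elements of $Z$. Then $X$ is a solution of $M/F$. By Fact~\ref{fact:repair}, there is $D\subseteq X$ with $|D|=|Z|$ such that $X'=X\sm D$ is a solution of $M/Z$.

Suppose that $X'$ has a $\sigma$-improvement $Y$ in $M/Z$. We work in $M/(Y\cup F)$. Here $G$ is independent. The set $D$ has rank at least $k|D|-k\sigma$, because it is independent in $M/(X'\cup F)$ and $|Y\sm X'|\le\sigma$. Choose blocks $D'\subseteq D$ and elements $G'\subseteq G$ such that $|D'|=|G'|$, the set $(D\sm D')\cup G'$ is independent, and $|D'|$ is minimum. The choice $(D,G)$ shows that this is possible. Extend this set to a basis $J$ of $D\cup G'$. At most $|D'|+k\sigma$ elements are omitted, and all lie in blocks of $D'$.

By minimality, every block of $D'$ has an omitted element. Suppose that a block has exactly one, say $x$. If the circuit in $J+x$ contained some $g\in G'$, we could drop the block from $D'$ and $g$ from $G'$. So $x$ is spanned by $J\sm G'$, which is an independent subset of $D$. By the bound on the rank of $D$, there are at most $k\sigma$ such elements $x$. Counting omitted elements gives $2|D'|-k\sigma\le|D'|+k\sigma$, that is, $|D'|\le2k\sigma$.

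The set $Y\cup F$ is independent in $M$. So $Y$, $D\sm D'$, and the blocks of $Z$ that meet $G'$ together form a solution of $M$. It has $|Y|+|D|=|X|+1$ blocks, and at most $\sigma+2k\sigma$ of them lie outside $X$. This contradicts the assumption on $X$.

Finally, suppose that $|Z|>|X|$. Apply what we have proved to a subcollection $Z'\subseteq Z$ of size $|X|$. It shows that the empty solution is $\sigma$-optimal in $M/Z'$. But any block of $Z\sm Z'$ improves it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lsv}]
Write $g=2|B|-k|X|$. If $X$ is $1$-optimal, then $B$ has a subcollection of size at least $g$ that is loose over $X$. Indeed, a basis of $B$ in $M/X$ has at least $k|B|-k|X|=(k-2)|B|+g$ elements, and it contains no whole block. So it has $k-1$ elements in at least $g$ blocks. In particular $g\le|B|$, which means that $|B|\le k|X|$.

Let $(*_j)$ be the statement that, in every instance, $g\le2^{-j}|B|$ for all solutions $B$ and all $(2k+1)^j$-optimal solutions $X$. We have just proved $(*_0)$. Assume $(*_j)$. Let $X$ be $(2k+1)^{j+1}$-optimal, and let $Z\subseteq B$ be loose over $X$. Lemma~\ref{lem:lift} gives a $(2k+1)^j$-optimal solution $X'$ of $M/Z$. Applying $(*_j)$ to $X'$ and $B\sm Z$ in $M/Z$, we get
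\[
g+|Z|\le g+(k-2)|Z|=2|B\sm Z|-k|X'|\le2^{-j}|B| .
\]
This is the inequality of the lemma for $j$. Choosing $Z$ with $|Z|\ge g$ gives $(*_{j+1})$ and completes the induction.
\end{proof}

\end{document}
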